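\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{hyp}{Hypothesis}[section]
\numberwithin{equation}{section}

\title[Charge correlations of gradient fields]{On charge correlations of two dimensional gradient fields with convex potential}
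\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper studies the correlations $\langle\exp\sum_j\mu_j\phi(x_j)\rangle$ of the massless gradient field on $\Z^2$ with a uniformly convex potential. For imaginary $\mu_j$ they include the fractional charge correlations of the dipole gas. They have previously been compared with Gaussian correlations for real charges, for small charges, or for nearly quadratic potentials. Here they are shown to obey the Coulomb gas formula, with an entire amplitude and a power law error, for all complex charges and every $C^2$ potential whose Hessian is bounded above and below. The proof adapts an interpolation argument and a covariance formula which Conlon and Dabkowski used for averaged Green's functions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $V:\R^2\to\R$ be a $C^2$ function whose Hessian satisfies
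\be\label{A1}
\la I\ \le\ V''(\cdot)\ \le\ I,\qquad 0<\la\le1 .
\ee
For a real function $\phi$ on $\Z^2$, or on the periodic box $\La_N=(\Z/N\Z)^2$, let $\na\phi(x)$ be the vector with components $\phi(x+\mathbf e_i)-\phi(x)$, $i=1,2$. Let $\cG_N$ be the space of gradients $\om=\na\phi$ on $\La_N$. We write $\langle\cdot\rangle_N$ for the probability measure on $\cG_N$ with density proportional to $e^{-H(\om)}$, where $H(\om)=\sum_xV(\om(x))$. The field $\om$ has mean zero, and the Brascamp--Lieb inequality \cite{bl} gives
\be\label{B1}
\big\langle e^{[h,\om]}\big\rangle_N\ \le\ e^{\|h\|_2^2/2\la}\quad\text{for real }h,\qquad\text{where } [h,\om]=\sum_xh(x)\cdot\om(x).
\ee
Hence these measures have weak limit points as $N\to\infty$. We fix any one of them and denote it by $\langle\cdot\rangle$. It is a translation invariant measure on gradient fields on $\Z^2$ and satisfies (\ref{B1}). Uniqueness of the limit, for which see \cite{fsp}, will not be needed.

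Our subject is the behavior at large distances of the charge correlations
\be\label{C1}
\Big\langle\exp\sum_{j=1}^n\mu_j\phi(x_j)\Big\rangle,\qquad\mu_j\in\mathbb C,\quad\sum_{j=1}^n\mu_j=0 .
\ee
The most important case is $\langle e^{i\rho\{\phi(x)-\phi(0)\}}\rangle$ with $\rho$ real. This is the two point function of the spin $e^{i\rho\phi}$ in a model of interacting spin waves. For $V(\om)=|\om|^2/2-z(\cos\om_1+\cos\om_2)$ it is the correlation of two external charges $\pm\rho$ in the lattice dipole gas. That potential satisfies (\ref{A1}), after a rescaling of $\phi$, whenever $|z|<1$.

By the theorems of Naddaf and Spencer \cite{ns} and Giacomin, Olla and Spohn \cite{gos}, smooth averages of $\phi$ converge to those of a Gaussian free field with a homogenized matrix $\ba$. One therefore expects the two point function to decay like $|x|^{-g\rho^2}$, where
\be\label{D1}
g=\frac1{2\pi\sqrt{\det\ba}} .
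\ee
The central limit theorem does not imply this. The variance of $\phi(x)-\phi(0)$ is only of order $\log|x|$, while the oscillating expectation has to be computed to within a negative power of $|x|$, and the power grows with $\rho$.

For the dipole gas, power law bounds go back to Fr\"ohlich and Spencer \cite{fs}, and Dimock and Hurd \cite{dh} studied correlations at small activity by the renormalization group. Conlon and Spencer \cite{cs2} took up the problem for convex $V$. For $\la>1/2$ and $V'''$ bounded, they showed that $\log\langle e^{\mu\{\phi(x)-\phi(0)\}}\rangle$ differs from its Gaussian approximation by a bounded amount when $\mu$ is real. The closest earlier work is that of Conlon and Dabkowski \cite{cd1}, who went beyond \cite{dh,cs2} with a new stochastic dynamics and showed that charge correlations of the dipole gas are close to Gaussian. As far as I know, that approach reaches complex charges only when $V$ is analytic and the imaginary parts are small. Real exponential moments were also estimated by Belius and Wu \cite{bw}. The local limit theorem of Wu \cite{wu} bounds the characteristic function at fixed $\rho$ by a power whose exponent is not sharp.

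Here we prove the expected law for all charges, assuming only (\ref{A1}). We write $|x|_\ba=(x\cdot\ba^{-1}x)^{1/2}$.

\begin{theorem}\label{T1}
Suppose $V$ satisfies (\ref{A1}). There are a symmetric positive definite matrix $\ba$, an entire function $A(\cdot)$ which is positive on $\R$, and $\alpha>0$ depending only on $\la$, with the following property. Let $x_1,\dots,x_n\in\Z^2$ have mutual distances at least $R\ge1$. Let $\mu_1,\dots,\mu_n\in\mathbb C$ satisfy $\sum_j\mu_j=0$ and $|\mu_j|\le M$. Then, with $g$ as in (\ref{D1}),
\be\label{E1}
\Big\langle\exp\sum_{j=1}^n\mu_j\phi(x_j)\Big\rangle\ =\ \prod_{j<l}|x_j-x_l|_\ba^{-g\mu_j\mu_l}\ \Big\{\prod_{j=1}^nA(\mu_j)+O(R^{-\alpha})\Big\}.
\ee
The implied constant depends only on $\la,n,M$.
\end{theorem}

In particular, for every real $\rho$,
\be\label{F1}
\big\langle e^{i\rho\{\phi(x)-\phi(0)\}}\big\rangle\ =\ \frac{|A(i\rho)|^2+O(|x|^{-\alpha})}{|x|_\ba^{\,g\rho^2}} .
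\ee
The zeros of $A$ are isolated, so the decay exponent is exactly $g\rho^2$ for all $\rho$ outside a discrete set. On that set, if it is not empty, the decay is faster. Convexity is essential to the proof, and no claim is made about models with vortices.

The main step concerns general complex fields $h\in\ell_2$. By (\ref{B1}) the function
\be\label{G1}
F(h)=\big\langle e^{[h,\om]}\big\rangle\,e^{-Q(h)/2},\qquad Q(h)=\big\langle[h,\om]^2\big\rangle,
\ee
is entire on complex $\ell_2$. It is identically $1$ for a Gaussian field. The electric field of a dipole has an $\ell_2$ norm which diverges as the charges separate, but its weak $\ell_2$ norm stays bounded.

\begin{theorem}\label{T2}
Suppose $V$ satisfies (\ref{A1}). There is $p>2$, depending only on $\la$, such that all complex $h,h'\in\ell_2$ with $\|h\|_{2,w},\|h'\|_{2,w}\le M$ satisfy
\be\label{H1}
|F(h)|\le C,\qquad|F(h)-F(h')|\le C\|h-h'\|_p^{1/2},
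\ee
where $C$ depends only on $\la$ and $M$.
\end{theorem}

In the appendix we deduce that for $g\rho^2<2$ the rescaled spin field converges to imaginary multiplicative chaos.

\subsection*{Notation}
\begin{itemize}
\item A field is a function on $\Z^2$ or $\La_N$ with values in $\mathbb C^2$. The pairing $[\cdot,\cdot]$ is bilinear, with no complex conjugation. On $\La_N$ and on $\T^2=[-\pi,\pi]^2$, $|\cdot|$ is the periodic distance to $0$.
\item $\|\cdot\|_p$ is the norm of $\ell_p$, and $p'$ is the dual exponent. The weak norm is defined by $\|h\|_{2,w}^2=\sup_{s>0}s^2\,\#\{x:|h(x)|>s\}$.
\item For a field $h$ and $z\in\mathbb C$ we put $h^z=\Re h+z\Im h$. Thus $h^i=h$, $h^z$ is real for real $z$, and $|h^z(x)|\le4|h(x)|$ when $|z|\le3$.
\item $D^nF(h)[f_1,\dots,f_n]$ is the derivative in the directions $f_1,\dots,f_n$.
\item $e(\xi)$ is the column vector with entries $e^{i\xi_j}-1$. The symbol of a translation invariant operator $O$ is defined by $O(ve^{i\xi\cdot x})=O(\xi)ve^{i\xi\cdot x}$.
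\item Constants $C,c>0$ depend only on $\la$ and on their subscripts. They never depend on $N$.
\end{itemize}

\section{Tools for the proofs}
The method is taken from the paper \cite{cd2} of Conlon and Dabkowski on averaged Green's functions. There each term of a series has two bounds. One decays geometrically in the order $m$. The other, which comes from the work of Bourgain \cite{b}, has the spatial decay one wants but grows like $C^m$. A weighted geometric mean keeps part of both, and this removes any restriction on $\la$ \cite[Lemma 4.3]{cd2}.

We make the same trade between real and complex charges. When $F(h)$ is written as a sum over length scales, the terms decay geometrically for real $h$ and grow at most exponentially for complex $h$. This alone reaches only small imaginary parts. The new step is to interpolate first on a Taylor remainder of high order, which makes the growth rate arbitrarily small (Lemma \ref{L31}).

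In \S3 and \S4 the theorems are derived from two hypotheses about real fields. Both are proved in \S6, using the dynamics of \cite{cd1} and \cite[\S6]{cd2}. The argument needs derivatives of all orders, and \S5 supplies them by a Gaussian convolution of the measure. The following standard facts will be used.

\begin{lem}\label{L21}
Let $u$ be entire, with $|u|\le K$ on the disc $|z|\le3$ and $|u|\le\ve$ on $[-3,3]$. Then $|u(i)|\le\sqrt{\ve K}$.
\end{lem}
This is the two constants theorem \cite[\S4.3]{r} for the upper half disc, in which the arc has harmonic measure $\frac4\pi\arctan\frac13<\frac12$ at $i$.

\begin{lem}\label{L22}
Let $e^{-\Phi}$ be a probability density on a Euclidean space, where $\Phi$ is $C^2$ and $\Phi''$ is bounded above and below by positive constants. Let $X_t$ be the stationary solution of $dX_t=-\Phi'(X_t)dt+\sqrt2\,dw_t$, with $w$ a Brownian motion. Let $J_t$ solve $\partial_tJ_t=-\Phi''(X_t)J_t$, $J_0=I$. Then for $C^1$ functions $G_1,G_2$ with polynomially bounded gradients,
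\be\label{A2}
{\rm cov}(G_1,G_2)=\int_0^\infty\E\,[G_1'(X_t),J_tG_2'(X_0)]\,dt .
\ee
If $\Phi''\ge I$, the centered moments of a $1$-Lipschitz function are bounded by constants depending only on their order.
\end{lem}
Formula (\ref{A2}) is that of Helffer and Sj\"ostrand \cite{hs}. It follows from the identity ${\rm cov}(G_1,G_2)=\int_0^\infty\langle[(P_tG_1)',G_2']\rangle\,dt$ for the semigroup $P_t$, on differentiating the flow. The last statement is Gaussian concentration \cite[Chapter 5]{bgl}.

Let $\cP$ be the orthogonal projection onto $\cG_N$. Its symbol is $e(\xi)e(\xi)^*/|e(\xi)|^2$ for $\xi\ne0$, and $\cP(0)=0$. For $y\in\La_N$ and $k\ge0$, let $\ell_{2,k,y}$ be the space with norm $\|(1+|\cdot-y|)^kf\|_2$.

\begin{lem}\label{L23}
The kernel of $\cP$ is bounded by $C(1+|x|)^{-2}$. The operator $\cP$ is bounded on $\ell_{4/3}$, $\ell_4$ and $\ell_{2,1/2,y}$, uniformly in $N$ and $y$.
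\end{lem}
The kernel is the second difference of the periodic Green's function, and the operator bounds are the Calder\'on--Zygmund theorem and its weighted form \cite[Chapters I and V]{st}.

\section{Complex charge estimates from real charge estimates}
For real $h\in\ell_2$ let $W(h)=\log F(h)$.

\begin{hyp}\label{Hy1}
There are $p\in(2,3]$ and $\gamma\in(0,1/2]$, depending only on $\la$, such that for all real finitely supported $h,f_1,f_2,\dots$,
\begin{align}
|D^nW(h)[f_1,\dots,f_n]|\ &\le\ C_n\prod_{i=1}^n\|f_i\|_p,\qquad n\ge3,\label{A3}\\
|D^2W(h)[f_1,f_2]|\ &\le\ C\sum_{x,y}\frac{|f_1(x)||f_2(y)|}{(1+|x-y|)^\gamma}.\label{B3}
\end{align}
\end{hyp}

We assume this throughout the section, and put $\beta=1-2/p$. By continuity (\ref{A3}) extends to real fields in $\ell_2$. Since $W$, $DW$ and $D^2W$ vanish at $0$, we obtain $|W(h)|\le C\|h\|_p^3$, and also
\be\label{C3}
|D^nF(h)[f,\dots,f]|\le C_{n,M}\|f\|_p^n\qquad\text{for real }h,f,\quad\|h\|_p\le M,\quad n\ge0 .
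\ee
For complex $h$ we have $\Re Q(h)=Q(\Re h)-Q(\Im h)$. This gives the crude bound
\be\label{D3}
|F(h)|\ \le\ F(\Re h)\,e^{Q(\Im h)/2}\ \le\ \exp\big\{C\|h\|_p^3+\|h\|_2^2/2\la\big\}.
\ee

Suppose $\|h\|_{2,w}\le M$ with $M\ge1$. For $t\ge0$ let $h_t$ be the restriction of $h$ to the set where $|h|>Me^{-t}$. Then $h_0=0$, and integration of the distribution function gives
\be\label{E3}
\|h_t\|_2^2\le M^2(1+2t),\qquad\|h-h_t\|_p\le CMe^{-\beta t}.
\ee

\begin{lem}\label{L31}
For $0<\ve\le1$ and complex $h\in\ell_2$ with $\|h\|_{2,w}\le M$,
\be\label{F3}
|F(h)|\le C_{M,\ve}\,e^{\ve\|h\|_2^2}.
\ee
\end{lem}
\begin{proof}
Put $m=\|h\|_2^2$ and $\tau=\ve\la/(32M^2)$, and let $K$ be the least integer with $K\beta\tau\ge9/\la$. We split $h=f+k$ with $f=h_{\tau m}$, and define the entire functions
\[
T(z)=\sum_{n<K}\frac1{n!}D^nF(f^z)[k^z,\dots,k^z],\qquad u(z)=F(h^z)-T(z).
\]

Let $|z|\le3$ and $|s|\le(1+\sqrt m)^{-1}$. By (\ref{E3}), the field $f^z+sk^z$ has $\ell_p$ norm at most $CM$ and squared $\ell_2$ norm at most $16\{M^2(1+2\tau m)+1\}$. Hence (\ref{D3}) gives $|F(f^z+sk^z)|\le C_Me^{\ve m/2}$. Cauchy's estimate in $s$ then yields
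\be\label{G3}
|T(z)|\ \le\ C_MK(1+\sqrt m)^Ke^{\ve m/2}\ \le\ C_{M,\ve}\,e^{\ve m},\qquad|z|\le3 .
\ee
We also have $|F(h^z)|\le C_Me^{8m/\la}$ by (\ref{D3}). Therefore $|u|\le C_{M,\ve}e^{9m/\la}$ on the disc.

For $z\in[-3,3]$ all the fields are real, and $u(z)$ is a Taylor remainder. By (\ref{C3}) and (\ref{E3}),
\[
|u(z)|\ \le\ C_{K,M}\|k\|_p^K\ \le\ C_{M,\ve}\,e^{-K\beta\tau m}\ \le\ C_{M,\ve}\,e^{-9m/\la}.
\]
Lemma \ref{L21} gives $|u(i)|\le C_{M,\ve}$. As $F(h)=T(i)+u(i)$, the result follows from (\ref{G3}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We may take $M\ge1$. For $j=0,1,\dots$ let
\[
u_j(z)=F((h_{j+1})^z)-F((h_j)^z),\qquad\text{so that}\qquad F(h)=1+\sum_{j\ge0}u_j(i).
\]
On $[-3,3]$ we have $|u_j|\le C_Me^{-\beta j}$, by (\ref{C3}) and (\ref{E3}). For $|z|\le3$ both fields have weak norm at most $4M$ and squared $\ell_2$ norm at most $16M^2(3+2j)$. So Lemma \ref{L31} with $\ve=\beta/(64M^2)$ gives $|u_j|\le C_Me^{\beta j/2}$ on the disc. By Lemma \ref{L21}, $|u_j(i)|\le C_Me^{-\beta j/4}$. Summation proves the first inequality in (\ref{H1}).

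It follows that $F(h^z)-F(h'^z)$ is bounded by $C_M$ on the disc. On $[-3,3]$ it is bounded by $C_M\|h-h'\|_p$, by (\ref{C3}). Lemma \ref{L21} now gives the second inequality.
\end{proof}

A field $h$ with finite weak norm belongs to $\ell_p$. By (\ref{H1}) we can therefore extend $F$ to such fields by $F(h)=\lim_{r\to\infty}F(h\mathbf 1_{|x|\le r})$. The extension is translation invariant, satisfies (\ref{H1}), and is positive on real fields. It is entire along complex lines, being a locally bounded limit of entire functions.

Let $\cE$ be the electric field of a unit charge at $0$. This is the multiple of the gradient of the potential kernel of $\Z^2$ for which $\na^*\cE=\delta_0$. The expansion of the potential kernel \cite[\S4.4]{ll} shows that $|\cE(x)|\le C/(1+|x|)$, and that $\cE(\cdot-y)-\cE\in\ell_2$ for each $y$. In particular $\|\cE\|_{2,w}<\infty$.

\begin{proposition}\label{P31}
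If $x_1,\dots,x_n$ have mutual distances at least $R\ge1$, and $|\mu_j|\le M$, then
\be\label{H3}
\Big|F\Big(\sum_j\mu_j\cE(\cdot-x_j)\Big)-\prod_jF(\mu_j\cE)\Big|\ \le\ C_{n,M}R^{-\beta\gamma/8}.
\ee
\end{proposition}
\begin{proof}
All fields in this proof have weak norm at most $C_{n,M}$, so by (\ref{H1}) we may assume $R\ge5$. Put $r=R^{\gamma/4}\le R/4$. Let $f_j$ be the restriction of $\mu_j\cE(\cdot-x_j)$ to the disc $|x-x_j|\le r$. Then $\|f_j\|_1\le C_Mr$, and the part discarded has $\ell_p$ norm at most $C_Mr^{-\beta}$. By (\ref{H1}), the left side of (\ref{H3}) is at most $|u(i)|+C_{n,M}r^{-\beta/2}$, where
\[
u(z)=F\Big(\sum_jf_j^z\Big)-\prod_jF(f_j^z).
\]
For real finitely supported $f,k$ one has
\[
W(f+k)-W(f)-W(k)=\int_0^1\!\!\int_0^1D^2W(sf+tk)[f,k]\,ds\,dt .
\]
The supports of the $f_j$ are at least $R/2$ apart. Adding the fields one at a time and using (\ref{B3}), we find $|u|\le C_{n,M}r^2R^{-\gamma}$ on $[-3,3]$. On the disc $|u|\le C_{n,M}$. Hence $|u(i)|\le C_{n,M}rR^{-\gamma/2}$, and (\ref{H3}) follows.
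\end{proof}

\section{Variance asymptotics from a Fourier representation}
It remains to evaluate the Gaussian factor $e^{Q/2}$. Let $v(x)=\langle\{\phi(x)-\phi(0)\}^2\rangle$. The following representation is of the type introduced for averaged Green's functions in \cite{cn,cs1}. For smoother potentials, quantitative homogenization of the covariance was obtained in \cite{cf,aw}.

\begin{hyp}\label{Hy2}
There is a periodic function $q$ on $\T^2$, with values in the complex $2\times2$ matrices, which satisfies $|q|\le C$ and $|q(\xi)-q(\xi')|\le C|\xi-\xi'|^\beta$. The function $m(\xi)=e(\xi)^*q(\xi)e(\xi)$ satisfies $\la|e(\xi)|^2/9\le m(\xi)\le|e(\xi)|^2$, and
\be\label{A4}
v(x)+2=\frac1{2\pi^2}\int_{\T^2}\frac{1-\cos x\cdot\xi}{m(\xi)}\,d\xi,\qquad x\ne0 .
\ee
\end{hyp}

Since $e(\xi)=i\xi+O(|\xi|^2)$, we have $m(\xi)=\xi\cdot q(0)\xi+O(|\xi|^{2+\beta})$. So $\xi\cdot q(0)\xi=\xi\cdot\ba\xi$ for a real symmetric matrix $\ba$ with $\la I/9\le\ba\le I$. This defines the matrix in Theorem \ref{T1}.

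\begin{proposition}\label{P41}
There is a real number $v_0$, with $|v_0|\le C$, such that
\be\label{B4}
\big|v(x)-2g\log|x|_\ba-v_0\big|\le C|x|^{-\beta/2},\qquad x\ne0 .
\ee
\end{proposition}
\begin{proof}
We may assume $|x|$ large. Let $\chi(\xi)=\chi_0(\sqrt{\xi\cdot\ba\xi})$ be a smooth cutoff, equal to $1$ near $0$ and supported in $|\xi|<1$. Write $1/m=\chi/(\xi\cdot\ba\xi)+r$. The first term contributes to (\ref{A4}) the amount
\[
2g\int_0^\infty\{1-\mathsf J_0(t|x|_\ba)\}\chi_0(t)\frac{dt}t\ =\ 2g\log|x|_\ba+{\rm const}+O(|x|^{-1/2}),
\]
where $\mathsf J_0(t)=O(t^{-1/2})$ is the Bessel function.

The remainder satisfies $|r(\xi)|\le C|\xi|^{\beta-2}$, so it is integrable. For $|\theta|\le|\xi|/2$ it also satisfies
\[
|r(\xi+\theta)-r(\xi)|\le C\big\{|\theta|^\beta|\xi|^{-2}+|\theta||\xi|^{-3}\big\}.
\]
Using the first bound for $|\xi|\le2|\theta|^{1/2}$ and the second elsewhere, we obtain $\|r(\cdot+\theta)-r\|_{L^1}\le C|\theta|^{\beta/2}$ for small $\theta$. The choice $\theta=\pi x/|x|^2$ shows that $\int r(\xi)\cos(x\cdot\xi)\,d\xi=O(|x|^{-\beta/2})$.
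\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Since the charges sum to zero, $h=\sum_j\mu_j\cE(\cdot-x_j)$ lies in $\ell_2$. Summing along paths, we can write $\sum_j\mu_j\phi(x_j)=[f,\om]$ with $f$ finitely supported and $\na^*f=\na^*h$. By Fourier analysis, a divergence free field in $\ell_2$ is a limit of finitely supported ones, so it pairs to zero with $\om$. Hence $[h,\om]=[f,\om]$, and (\ref{C1}) equals $F(h)e^{Q(h)/2}$.

Using neutrality and Proposition \ref{P41},
\begin{align*}
Q(h)&=-\sum_{j<l}\mu_j\mu_l\,v(x_j-x_l)\\
&=-2g\sum_{j<l}\mu_j\mu_l\log|x_j-x_l|_\ba+\frac{v_0}2\sum_j\mu_j^2+O(R^{-\beta/2}).
\end{align*}
Proposition \ref{P31} now gives (\ref{E1}), with $A(\mu)=e^{v_0\mu^2/4}F(\mu\cE)$ and $\alpha=\beta\gamma/8$.
\end{proof}

\section{The smoothed gradient field}
In this section and the next we work on $\La_N$. Let $\zeta(x)$, $x\in\La_N$, be independent standard normal variables, independent of $\om$, and put $\eta=\om+\na\zeta$. Adding an independent Gaussian field does not change the function (\ref{G1}), and it increases $v(x)$ by $2$ for $x\ne0$. We may therefore study $\eta$ in place of $\om$. A single Gaussian integration has been used to improve a gradient Hamiltonian before, for instance in \cite{cdm}.

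The density of $\eta$ on $\cG_N$ is proportional to $e^{-U}$, where for $\eta=\na\psi$,
\be\label{A5}
e^{-U(\eta)}=\int e^{-H(\eta-\na\zeta)-\|\zeta\|_2^2/2}\,d\zeta=\int e^{-H(\na\phi)-\|\phi-\psi\|_2^2/2}\,d\phi .
\ee
The second form shows that $U$ is smooth. Let $\nu_\psi$ be the probability measure on $\R^{\La_N}$ whose density is proportional to the last integrand. The first form shows that the gradient of $U$ on $\cG_N$ is $\cP B_0(\eta)$, where $B_0(\eta)(x)$ is the mean of $V'(\na\phi(x))$ under $\nu_\psi$.

\begin{lem}\label{L51}
On $\cG_N$ one has $\la I/9\le U''\le I$.
\end{lem}
\begin{proof}
For $f\in\cG_N$, the quantity $D^2U[f,f]$ is the $\nu_\psi$ mean of $D^2H[f,f]$ minus the variance of $DH[f]$. This gives the upper bound.

Since $\|\na\zeta\|_2^2\le8\|\zeta\|_2^2$, the Schwarz inequality gives
\[
\|f\|_2^2\le(1/\la+8)\big\{\la\|f-\na\zeta\|_2^2+\|\zeta\|_2^2\big\}.
\]
So $H(\eta-\na\zeta)+\|\zeta\|_2^2/2-\la\|\eta\|_2^2/18$ is jointly convex in $(\eta,\zeta)$. The lower bound follows from Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{bl}.
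\end{proof}

Let $\kappa(x;y_1,\dots,y_n)$ be the joint cumulant of $V'(\na\phi(x)),\phi(y_1),\dots,\phi(y_n)$ under $\nu_\psi$. It depends on $\psi$ only through $\eta$.

\begin{lem}\label{L52}
For $n\ge1$, and uniformly in $\eta$,
\be\label{B5}
|\kappa(x;y_1,\dots,y_n)|\le C_ne^{-c_nL},\qquad L=\max_i|y_i-x| .
\ee
\end{lem}
\begin{proof}
We apply Lemma \ref{L22} to $\nu_\psi$. Its Hessian $I+\na^*V''\na$ lies between $I$ and $9I$, and couples only sites at sup-norm distance at most $1$. Hence $\|J_t\|\le e^{-t}$. By the Dyson series, the block of $J_t$ between two sets at sup-norm distance $r$ also has norm at most $\sum_{m\ge r}(9t)^m/m!\le e^{25t-r}$. The geometric mean of these bounds with weights $51/52$ and $1/52$ is $e^{-t/2-r/52}$. So if $G_1,G_2$ depend on two such sets,
\be\label{C5}
|{\rm cov}(G_1,G_2)|\le2e^{-r/52}\,\|G_1'\|_{L^2(\nu_\psi)}\|G_2'\|_{L^2(\nu_\psi)} .
\ee

We may center the $n+1$ variables in $\kappa$. They are Lipschitz, so their moments are then bounded. Ordering the points $x,y_1,\dots,y_n$ by distance from $x$, we split them into two nonempty groups at distance at least $L/n$. The cumulant is a polynomial in the joint moments, and it vanishes if each moment is replaced by the product of its factors from the two groups. By (\ref{C5}) this replacement changes each moment by at most $C_ne^{-cL/n}$.
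\end{proof}

Choose shortest lattice paths between all pairs of points of $\La_N$, in a way that commutes with translations. For a field $f$, let $f(x\to y)$ be its signed sum along the path from $x$ to $y$, so that $(\na\chi)(x\to y)=\chi(y)-\chi(x)$. For arbitrary fields $f_i$ and $n\ge1$ define
\[
B_n(\eta)[f_1,\dots,f_n](x)=\sum_{y_1,\dots,y_n}\kappa(x;y_1,\dots,y_n)\prod_{i=1}^nf_i(x\to y_i).
\]

\begin{lem}\label{L53}
For $n\ge0$, the derivative of $B_n(\eta)[f_1,\dots,f_n]$ with respect to $\eta$ in a direction $f\in\cG_N$ is $B_{n+1}(\eta)[f_1,\dots,f_n,f]$. For $n\ge1$,
\be\label{D5}
|B_n(\eta)[f_1,\dots,f_n](x)|\ \le\ C_n\prod_{i=1}^n\sum_ze^{-c_n|z-x|}|f_i(z)| .
\ee
\end{lem}
\begin{proof}
The field $\psi$ enters $\nu_\psi$ through the factor $e^{[\psi,\phi]}$. Differentiating a cumulant in the direction $\chi$ therefore adds $[\chi,\phi]$ to its arguments. Since $\kappa(x;\cdot)$ depends only on $\na\psi$, we may replace $\chi$ by $\chi-\chi(x)$. This proves the first statement. The bound (\ref{D5}) follows from (\ref{B5}), because every point $z$ on the path from $x$ to $y$ has $|z-x|\le|y-x|$.
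\end{proof}

\section{Dynamics of the smoothed field}
For a real field $h$ we consider the equation on $\cG_N$,
\be\label{A6}
d\eta_t=-\cP\{B_0(\eta_t)-h\}\,dt+\sqrt2\,\cP\,dw_t,
\ee
where $w$ is a standard Brownian motion in $\ell_2(\La_N;\R^2)$. This is the dynamics of \cite[\S6]{cd2}, applied to $U$. Its invariant density is proportional to $e^{-U(\eta)+[h,\eta]}$.

Put $b_t=I-B_1(\eta_t)$. By Lemma \ref{L53}, $U''(\eta_t)=I-\cP b_t\cP$ on $\cG_N$. The linearized flow $J_{t,s}$, $t\ge s$, is thus defined by
\be\label{B6}
\partial_tJ_{t,s}=-J_{t,s}+\cP b_t\cP J_{t,s},\qquad J_{s,s}=\cP .
\ee

\begin{lem}\label{L61}
There are $p\in(2,3]$ and $\gamma\in(0,1/2]$, depending only on $\la$, such that along every path $\eta_t$,
\be\label{C6}
\|J_{t,s}\|\le Ce^{-c(t-s)}\qquad\text{on each of }\ \ell_2,\ \ell_p,\ \ell_{p'},\ \ell_{2,\gamma,y}.
\ee
\end{lem}
\begin{proof}
By Lemma \ref{L51}, $\cP b_t\cP$ has norm at most $1-\la/9$ on $\ell_2$. By (\ref{D5}) and Lemma \ref{L23}, it has norm at most $C$ on $\ell_{4/3}$, $\ell_4$ and $\ell_{2,1/2,y}$. We interpolate in the exponent by the Riesz--Thorin theorem, and in the weight by the three lines theorem. If $p-2$ and $\gamma$ are small, the norm is then at most $1-\la/18$ on each space in (\ref{C6}). The operator $\cP$ is bounded on these spaces, so Gronwall's inequality for $e^{t-s}J_{t,s}$ gives the result.
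\end{proof}

\begin{proof}[Proof of Hypothesis \ref{Hy1}]
Third cumulants were estimated in a similar way in \cite{cs2,cd1}. We solve (\ref{A6}) with $\eta_0=0$. The noise is additive, so $\eta_t$ is pathwise smooth in $h$. Its first derivative is
\be\label{D6}
D\eta_t[f]=\int_0^tJ_{t,s}f\,ds,
\ee
and therefore $\|D\eta_t[f]\|_p\le C\|f\|_p$. For $n\ge2$ the chain rule gives
\be\label{E6}
D^n\eta_t[f_1,\dots,f_n]=-\sum_{\pi}\int_0^tJ_{t,s}\,B_{|\pi|}(\eta_s)\Big[\big(D^{|P|}\eta_s[f_P]\big)_{P\in\pi}\Big]\,ds .
\ee
Here $\pi$ runs over the partitions of $\{1,\dots,n\}$ with at least two blocks, and $f_P=(f_i)_{i\in P}$.

Since $p\le3$, we have $\ell_{p/2}\subset\ell_{p'}\subset\ell_p\subset\ell_\infty$. So (\ref{D5}) and H\"older's inequality give
\[
\|B_m(\eta)[k_1,\dots,k_m]\|_{p'}\le C_m\prod_i\|k_i\|_p,\qquad m\ge2 .
\]
By (\ref{C6}), (\ref{E6}) and induction on $n$,
\be\label{F6}
\|D^n\eta_t[f_1,\dots,f_n]\|_{p'}\le C_n\prod_i\|f_i\|_p,\qquad n\ge2,
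\ee
uniformly in $t$, $h$ and the noise.

By uniform convexity, $\E\eta_t$ converges as $t\to\infty$ to the mean of the invariant measure. This mean is the gradient of $Z(h)=\log\langle e^{[h,\eta]}\rangle_N$. For fixed $N$, each derivative of $h\mapsto\E\eta_t$ is bounded uniformly in $t$, so the derivatives converge as well. Pairing (\ref{F6}) with a field in $\ell_p$ gives (\ref{A3}) for $Z$. The weighted bound in (\ref{C6}) shows that the kernel of (\ref{D6}) is at most $C(1+|x-y|)^{-\gamma}$, which gives (\ref{B3}) for $Z$.

The finite volume version of $W$ is $Z(h)-\frac12D^2Z(0)[h,h]$, so it satisfies the same bounds. For finitely supported fields its derivatives are expressed by moments of $\om$ under tilted measures. By (\ref{B1}) these converge along the sequence of $N$ that defines $\langle\cdot\rangle$.
\end{proof}

For the second hypothesis we take $h=0$. Let $\eta_t$, $t\in\R$, be the stationary solution of (\ref{A6}), obtained by starting the dynamics in the remote past. It is a function of the noise. On bounded continuous functions $f:\R\to\ell_2$ we define the operators
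\[
(bf)_t=b_tf_t,\qquad(\cT f)_t=\int_{-\infty}^te^{-(t-s)}\cP f_s\,ds,\qquad(\cR f)_t=\int_{-\infty}^tJ_{t,s}f_s\,ds .
\]
By (\ref{B6}), $\cR=\sum_{m\ge0}\cT(b\cT)^m$, and the series converges because $\|\cP b_t\cP\|\le1-\la/9$. Put $\cS=b+b\cR b$. Then
\be\label{G6}
\begin{gathered}
(I-b\cT)^{-1}=I+b\cR,\qquad(I-\cT b)^{-1}=I+\cR b,\\
\cS=b(I-\cT b)^{-1}=(I-b\cT)^{-1}b,\qquad\cR=\cT+\cT\cS\cT .
\end{gathered}
\ee

For a deterministic field $f$, regarded as constant in time, define $Sf=\E(\cS f)_t$. This does not depend on $t$. The operator $S$ is translation invariant and has norm at most $C$ on $\ell_2$. By (\ref{A2}) the covariance operator of $\eta$ is $f\mapsto\E(\cR f)_0$. By (\ref{G6}) it equals $\cP+\cP S\cP$.

The next lemma plays the part of the covariance estimates in \cite[\S\S5,6]{cd2}. The use of a Poincar\'e inequality for this purpose follows \cite{cs1}.

\begin{lem}\label{L62}
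For every deterministic operator $\Gamma$ and deterministic field $f$,
\be\label{H6}
\E\,\big\|\Gamma\{(\cS f)_t-Sf\}\big\|_2^2\ \le\ C\,\|\Gamma\|_{\ell_{p'}\to\ell_2}^2\,\|f\|_2^2 .
\ee
\end{lem}
\begin{proof}
Take $t=0$. Let $\mathsf D$ be the derivative under shifts $dw_r\to dw_r+k_r\,dr$ of the noise, with $k\in L^2(\R;\ell_2)$. The Gaussian Poincar\'e inequality \cite[\S5.5]{bo} bounds the left side of (\ref{H6}) by $\E\|\Gamma\,\mathsf D(\cS f)_0\|_{\rm HS}^2$, where $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm.

We have $\mathsf D\eta_s[k]=\sqrt2\int_{-\infty}^sJ_{s,r}k_r\,dr$, so $\mathsf D\eta_s$ has operator norm at most $C$. From (\ref{G6}), $\mathsf D\cS=(I+b\cR)(\mathsf Db)(I+\cR b)$. Put $u=(I+\cR b)f$, so that $\|u_s\|_2\le C\|f\|_2$, and let $L_s$ be the operator $B_2(\eta_s)[u_s,\cdot\,]$. By Lemma \ref{L53},
\be\label{I6}
\mathsf D(\cS f)_0=-L_0\,\mathsf D\eta_0-\int_{-\infty}^0b_0J_{0,s}L_s\,\mathsf D\eta_s\,ds .
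\ee
Let $\delta_{z,i}$ be the standard basis of $\ell_2$. By (\ref{D5}),
\[
\|L_s\delta_{z,i}\|_{p'}\le\|L_s\delta_{z,i}\|_1\le C\sum_ye^{-c|y-z|}|u_s(y)| .
\]
Hence $\sum_{z,i}\|L_s\delta_{z,i}\|_{p'}^2\le C\|f\|_2^2$. Using (\ref{C6}) on $\ell_{p'}$, we obtain
\[
\|\Gamma b_0J_{0,s}L_s\|_{\rm HS}\le Ce^{cs}\,\|\Gamma\|_{\ell_{p'}\to\ell_2}\|f\|_2,\qquad s\le0 .
\]
The same bound with $s=0$ holds for $\Gamma L_0$. Inserting these bounds in (\ref{I6}) proves the lemma.
\end{proof}

\begin{proof}[Proof of Hypothesis \ref{Hy2}]
Let $\La_N^*\subset\T^2$ be the dual lattice. For $\theta\in\La_N^*$ and an operator $O$, write $O_\theta=e^{-i\theta\cdot x}Oe^{i\theta\cdot x}$. If $O$ is translation invariant, then $O_\theta$ has symbol $O(\xi+\theta)$. The two expressions for $\cS$ in (\ref{G6}) give
\be\label{J6}
\cS_\theta-\cS=\cS_\theta(\cT_\theta-\cT)\cS+(I+b\cR)_\theta\,(b_\theta-b)(I+\cR b).
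\ee
By (\ref{D5}) the last term has norm at most $C|\theta|$.

Let $\Gamma=\cP_\theta-\cP$. By Lemma \ref{L23} its kernel is bounded by $C(1+|x|)^{-2}\min\{1,|\theta||x|\}$. For $1/r=1/2+1/p$, this kernel has $\ell_r$ norm at most $C|\theta|^{2-2/r}=C|\theta|^\beta$. Young's inequality gives $\|\Gamma\|_{\ell_{p'}\to\ell_2}\le C|\theta|^\beta$.

Now apply (\ref{J6}) to a deterministic field $f$ and take the expectation at time $0$. In the first term on the right, write $(\cS f)_s=Sf+Y_s$. The part $Sf$ contributes $S_\theta\Gamma Sf$. By (\ref{C6}), the part $Y$ contributes a field of norm at most $C\sup_s\E\|\Gamma Y_s\|_2$. By Lemma \ref{L62} this is at most $C|\theta|^\beta\|f\|_2$. In terms of symbols we have shown that
\be\label{K6}
\big|S(\xi')-S(\xi)-S(\xi')\{\cP(\xi')-\cP(\xi)\}S(\xi)\big|\le C|\xi'-\xi|^\beta,\qquad\xi,\xi'\in\La_N^* .
\ee

For $\xi\ne0$ the matrix $\cP(\xi)$ has rank one, so the covariance $\cP+\cP S\cP$ has symbol $\sigma(\xi)\cP(\xi)$ for a scalar $\sigma(\xi)$. By Lemma \ref{L51} and the Brascamp--Lieb inequality, $\sigma\le9/\la$. The covariance is at least $\langle U''\rangle_N^{-1}$, by the Cram\'er--Rao inequality, so $\sigma\ge1$. From $\cP S\cP=(\sigma-1)\cP$ we get
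\[
(I+\cP S)^{-1}=I-\cP S/\sigma,\qquad(I+S\cP)^{-1}=I-S\cP/\sigma,
\]
and both matrices are bounded. For $\xi\ne0$ define
\[
q_N=I-S(I+\cP S)^{-1}=I-(I+S\cP)^{-1}S .
\]
Direct multiplication gives $\cP q_N\cP=\cP/\sigma$, that is, $e^*q_Ne=|e|^2/\sigma$. If $X$ denotes the matrix on the left of (\ref{K6}), then
\[
q_N(\xi)-q_N(\xi')=\{I+S(\xi')\cP(\xi')\}^{-1}\,X\,\{I+\cP(\xi)S(\xi)\}^{-1}.
\]
Hence $q_N$ is bounded and H\"older continuous with exponent $\beta$, uniformly in $N$.

By Parseval's identity, for $x\ne0$ in $\La_N$,
\be\label{L6}
\big\langle\{\phi(x)-\phi(0)\}^2\big\rangle_N+2=\frac2{N^2}\sum_{\xi\in\La_N^*,\ \xi\ne0}\frac{1-\cos x\cdot\xi}{e(\xi)^*q_N(\xi)e(\xi)} .
\ee
Extend each $q_N$ to $\T^2$ with a comparable H\"older norm. Along a subsequence of the $N$ that define $\langle\cdot\rangle$, the extensions converge uniformly to a function $q$ with the stated bounds. For fixed $x$ the summand in (\ref{L6}) is bounded and converges uniformly away from $0$. The limit of (\ref{L6}) is therefore (\ref{A4}).
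\end{proof}

\appendix
\section{On the scaling limit of the spin field}
Let $\rho\ne0$ be real with $s=g\rho^2<2$, and let $f:\R^2\to\mathbb C$ be continuous with compact support. Let $\Theta$ be uniform on $[0,2\pi]$ and independent of $\phi$. Define
\[
X_\ve=\ve^{2-s/2}\sum_{x\in\Z^2}f(\ve x)\,e^{i\Theta+i\rho\{\phi(x)-\phi(0)\}} .
\]

\begin{corollary}
As $\ve\to0$, $X_\ve$ converges in law to the rotation invariant complex random variable $X$ with moments
\be\label{AA}
\E|X|^{2n}=|A(i\rho)|^{2n}\int\frac{\prod_{j<l}|x_j-x_l|_\ba^s\,|y_j-y_l|_\ba^s}{\prod_{j,l}|x_j-y_l|_\ba^s}\prod_{j=1}^nf(x_j)\overline{f(y_j)}\,dx_j\,dy_j .
\ee
\end{corollary}
Up to the constant factor, these are the moments of the imaginary multiplicative chaos \cite{jsw} of the free field with matrix $\ba$, taken with a uniform global phase.

\begin{proof}
The moments $\E X_\ve^n\overline{X_\ve}{}^m$ vanish for $m\ne n$. For $m=n$ they are Riemann sums, whose integrands converge at distinct points by Theorem \ref{T1}.

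To dominate the integrands, put $d(x,y)=1+|x-y|$. By Theorem \ref{T2} and Proposition \ref{P41}, the correlation of charges $i\rho$ at the $x_j$ and $-i\rho$ at the $y_j$ is at most a constant times the quotient in (\ref{AA}) formed with $d$. This includes coinciding points. Let $x_j,y_l$ minimize $d$ among pairs of opposite charges. By the triangle inequality, $d(x_k,x_j)\le2d(x_k,y_l)$ and $d(y_k,y_l)\le2d(y_k,x_j)$ for the remaining points. Removing such pairs one at a time bounds the quotient by
\[
C_n\sum_\pi\prod_jd(x_j,y_{\pi(j)})^{-s},
\]
where $\pi$ runs over permutations. After rescaling, this gives an integrable majorant because $s<2$. So the moments converge to (\ref{AA}).

Finally, regard the points $\ba^{-1/2}x_j$ and $\ba^{-1/2}y_l$ as complex numbers $z_j$ and $z_l'$. By Cauchy's determinant identity the quotient in (\ref{AA}) equals $|\det\{1/(z_j-z_l')\}|^s$. Expanding the determinant shows that (\ref{AA}) is at most $C_{f,\rho}^n(n!)^2$. These moments determine the law, and convergence in law follows.
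\end{proof}

\end{document}
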